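\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\uEnd}{\underline{\operatorname{End}}}
\newcommand{\bs}{\overline{\sigma}}
\newcommand{\bE}{\overline{E}}

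\title{The Calkin algebra has no anomalous symmetries\\ and no index-reversing automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study symmetries of the Calkin algebra $\cQ$ without set-theoretic hypotheses. We construct a unitary tensor functor from the category of $*$-endomorphisms of $\cQ$ to finite dimensional Hilbert spaces. The dimension of the space assigned to an endomorphism is the integer by which it multiplies the Fredholm index. It follows that $\cQ$ has no anomalous group actions, and that a unitary tensor category acts on $\cQ$ if and only if it has a unitary fiber functor. It also follows that no automorphism of $\cQ$ sends the unilateral shift to its adjoint, which answers a question of Brown, Douglas and Fillmore. We also show that isomorphisms between coronas of stable exact C*-algebras preserve the order on $K_0$. Thus stable AF algebras, and stable classifiable C*-algebras of real rank zero, are determined within their class by their coronas.
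\end{abstract}

\section{Introduction.}

A symmetry of an algebra of observables need not come from operators on any space of states. For a group of symmetries, a basic obstruction is a phase. The automorphisms multiply correctly only up to inner ones, and the correcting unitaries associate only up to a scalar. Following C.~Jones \cite{Jo}, this is formalized as follows.

\begin{defn}\label{def:anomalous}
Let $G$ be a group and $\omega\in Z^3(G,\text{U}(1))$. An \textit{$\omega$-anomalous action} of $G$ on a unital C*-algebra $A$ consists of automorphisms $\alpha_g$ and unitaries $m_{g,h}\in A$ such that, for all $g,h,k\in G$ and $x\in A$,
\begin{enumerate}
\item $m_{g,h}\,\alpha_g(\alpha_h(x))=\alpha_{gh}(x)\,m_{g,h}$,
\item $\omega(g,h,k)\,m_{gh,k}\,m_{g,h}=m_{g,hk}\,\alpha_g(m_{h,k})$.
\end{enumerate}
The action is \textit{anomalous} if $[\omega]\neq 1$ in $H^3(G,\text{U}(1))$.
\end{defn}

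Which anomalies occur on a given C*-algebra has been studied intensively since \cite{Jo}. For simple nuclear algebras there are $K$-theoretic obstructions \cite{EGP,Iz}, general constructions \cite{Kit}, and classification results \cite{GPS}. The corresponding question for non-invertible symmetries asks which unitary tensor categories act \cite{EJ,Kit}.

Our starting point is a contrast discovered in \cite{Jo}. A Roe algebra $C^*(X)$ has no anomalous actions, because every automorphism preserves the minimal ideal $\cK$ of compact operators and is therefore spatial. The quotient $C^*(X)/\cK$, on the other hand, can carry any anomaly of any finite group. This raises the question of how much a corona algebra remembers about the ideal that was divided out.

The fundamental case is the Calkin algebra $\cQ=B(H)/\cK$. Its symmetries depend on set theory. It has outer automorphisms under the Continuum Hypothesis \cite{PW}. Under the Open Coloring Axiom all its automorphisms are inner \cite{Fa11}, and its endomorphisms are amplifications \cite{Va}. Everything in this paper is proved in ZFC. Our first result says that outer symmetries, when they exist, are never anomalous.

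\begin{thm}\label{thm:anomalies}
No group has an anomalous action on $\cQ$. A unitary tensor category acts on $\cQ$ if and only if it admits a unitary fiber functor.
\end{thm}

The first step in the proof concerns the Fredholm index. Brown, Douglas and Fillmore asked whether some automorphism of $\cQ$ sends the unilateral shift to its adjoint, or equivalently acts by $-1$ on $K_1(\cQ)\cong\bZ$ \cite{BDF73,BDF77}. By \cite{Fa11} a negative answer is consistent with ZFC. To our knowledge it has remained open whether a positive answer is also consistent; see \cite{FGVV} for the history. It is not.

\begin{thm}\label{thm:BDF}
Every $*$-endomorphism $\rho$ of $\cQ$ acts on $K_1(\cQ)$ as multiplication by a non-negative integer $\deg\rho$. In particular, every automorphism of $\cQ$ preserves the Fredholm index, and sends each normal element to a unitary conjugate of itself.
\end{thm}

Both theorems are explained by the fact that $\deg\rho$ is the dimension of a Hilbert space, which depends functorially and multiplicatively on $\rho$. Let $\uEnd(\cQ)$ be the C*-tensor category of $*$-endomorphisms of $\cQ$, and let $\Hilb$ be that of finite dimensional Hilbert spaces.

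\begin{thm}\label{thm:fiber}
There is a unitary tensor functor $F:\uEnd(\cQ)\to\Hilb$ with $\dim F(\rho)=\deg\rho$ for every $\rho$.
\end{thm}

The positivity in Theorem \ref{thm:BDF} is not special to $\cQ$. For a C*-algebra $B$, write $\cQ(B)=M(B\otimes\cK)/(B\otimes\cK)$. The groups $K_0(B)\cong K_1(\cQ(B))$ and $K_1(B)\cong K_0(\cQ(B))$ are visibly invariants of this corona. We show that the order on $K_0(B)$ is an invariant too.

\begin{thm}\label{thm:positive}
Let $A$ and $B$ be C*-algebras with $B$ exact. For every $*$-homomorphism $\cQ(A)\to\cQ(B)$, the induced map $K_0(A)\to K_0(B)$ sends $K_0(A)^+$ into $K_0(B)^+$.
\end{thm}

Sakai asked whether separable simple non-unital C*-algebras are determined by their coronas. Elliott gave a positive answer for matroid algebras \cite{El74}, and there are strong rigidity theorems under forcing axioms (see \cite{FGVV}). We obtain the following without additional axioms. Here \textit{classifiable} means simple, separable, nuclear, $\mathcal Z$-stable and satisfying the UCT.

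\begin{cor}\label{cor:Sakai}
Let $A$ and $B$ be separable stable C*-algebras that are both AF, or both classifiable of real rank zero. Then $M(A)/A\cong M(B)/B$ if and only if $A\cong B$.
\end{cor}

Finally, the method applies to the coronas considered in \cite{Jo}.

\begin{thm}\label{thm:Roe}
Every automorphism of the Roe corona $C^*(\bN)/\cK$ of the half-line acts trivially on its $K_1$-group $\bZ$.
\end{thm}

The idea of the proofs is the following. Take a representation of a property (T) group in the Calkin algebra, and lift its generators to operators. A copy of a very large irreducible representation is spread over so many dimensions that compact errors cannot affect it. Its multiplicity space is therefore a genuine Hilbert space, not merely one defined modulo finite dimensions. An isometry commuting with the group in $\cQ$ acts injectively on this space, so its index there has a definite sign.

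Property (T) was first used to obstruct lifting from $\cQ$ by Wassermann \cite{Wa}. Kazhdan projections underlie the $K$-theoretic counterexamples of Skandalis \cite{Sk} and of Higson, Lafforgue and Skandalis \cite{HLS}. The closest antecedents of our argument are the work of Manuilov and Thomsen \cite{MT}, who use multiplicities of large irreducible representations to produce an extension with no homotopy inverse, and Farah's use of property (T) to distinguish $\cQ$ from other coronas \cite{Fa23}. Lemma \ref{lem:hypertrace} is a variant of an argument of Kirchberg \cite{Ki}. As we recall, Kazhdan projections on Hilbert--Schmidt operators also appear in recent constructions of non-MF groups; no result from there is used.

The paper is organized as follows. Section \ref{sec:background} collects definitions and standard facts. Section \ref{sec:mult} constructs the multiplicity spaces. Section \ref{sec:index} contains the applications to the index, and Section \ref{sec:anomalies} constructs the fiber functor.

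\section{Coronas and their symmetries: background and definitions.}\label{sec:background}

All homomorphisms are $*$-homomorphisms, and they need not be unital. An unadorned tensor product of C*-algebras is the minimal one.

\subsection{Stable coronas and the index.}

For every C*-algebra $B$ the $K$-groups of $M(B\otimes\cK)$ vanish \cite[12.2.1]{Bl}. Hence the boundary maps give isomorphisms $K_0(\cQ(B))\cong K_1(B)$ and
$$\kappa:K_1(\cQ(B))\to K_0(B).$$
We fix the sign so that if a unitary $u$ over $\cQ(B)$ lifts to an isometry $w$, then $\kappa[u]=[1-ww^*]$. The cone $K_0(B)^+$ consists of the classes of projections in $B\otimes\cK$. For $B=\bC$ we have $\cQ(B)=\cQ$, and $\kappa$ is minus the Fredholm index. The class $\mathsf s\in K_1(\cQ)$ of the unilateral shift satisfies $\kappa(\mathsf s)=1$, and $\deg\rho=\kappa(\rho_*\mathsf s)$.

\subsection{Endomorphism categories.}

The objects of $\uEnd(\cQ)$ are the endomorphisms of $\cQ$. A morphism $\rho\to\rho'$ is an element $t\in\rho'(1)\cQ\rho(1)$ with $t\rho(x)=\rho'(x)t$ for all $x$. The tensor product is composition on objects. For morphisms $t:\rho\to\rho'$ and $t':\eta\to\eta'$ it is $t\otimes t'=t\rho(t')$.

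An \textit{action} of a unitary tensor category $\mathcal C$ on $\cQ$ is a unitary tensor functor $\mathcal C\to\uEnd(\cQ)$. Every non-zero finitely generated projective Hilbert $\cQ$-module is isomorphic to $\cQ$. So, up to the convention for the order of tensor products, this is the usual notion of an action by bimodules. A \textit{unitary fiber functor} is a unitary tensor functor $\mathcal C\to\Hilb$.

\subsection{Invariant representations rule out anomalies.}

It is shown in \cite{Jo} that an anomalous action cannot preserve a pure state. We need the following version of this principle.

\begin{prop}\label{prop:breaking}
Let $(\alpha,m)$ be an $\omega$-anomalous action on a unital C*-algebra $\cA$. Suppose there is an irreducible representation $\Pi$ of $\cA$ such that $\Pi\circ\alpha_g$ is equivalent to $\Pi$ for every $g$. Then $[\omega]$ is trivial.
\end{prop}

\begin{proof}
Pick unitaries $V_g$ with $V_g\Pi(a)=\Pi(\alpha_g(a))V_g$. By irreducibility there are scalars $c(g,h)\in\text{U}(1)$ with $\Pi(m_{g,h})V_gV_h=c(g,h)V_{gh}$. Apply $\Pi$ to the second identity of Definition \ref{def:anomalous} and multiply on the right by $V_gV_hV_k$. This gives
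$$\omega(g,h,k)\,c(g,h)\,c(gh,k)=c(h,k)\,c(g,hk),$$
so $\omega$ is a coboundary.
\end{proof}

\subsection{Kazhdan projections.}\label{sec:Kazhdan}

Let $\Gamma=\mathrm{SL}_3(\bZ)$, which has property (T) \cite{BHV}. Fix a finite symmetric generating set $S$ containing the identity, and put
$$z=\frac1{|S|}\sum_{s\in S}s\in C^*(\Gamma).$$
By property (T), there is $0<r<1$ such that the spectrum of $z$ in the full group C*-algebra lies in $[-r,r]\cup\{1\}$. The spectral projection $p\in C^*(\Gamma)$ at $1$ is the \textit{Kazhdan projection}. In each unitary representation it acts as the projection onto the invariant vectors, and every vector $\eta$ satisfies
\begin{equation}\label{eq:gap}
\|\eta-p\eta\|\le(1-r)^{-1}\max_{s\in S}\|s\eta-\eta\|.
\end{equation}

For each prime $\ell$, the group $\Gamma$ acts doubly transitively on the projective plane over $\mathbb F_\ell$. This gives an irreducible representation of dimension $\ell^2+\ell$. We may therefore fix irreducible unitary representations $\sigma_n$ on spaces $E_n$, whose finite dimensions $d_n$ increase strictly and satisfy
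\begin{equation}\label{eq:growth}
(d_1+\dots+d_{n-1})/d_n\to0.
\end{equation}
Write $\bs_n$ for the conjugate representation on $\bE_n$. For a Hilbert space $L$ we identify $L\otimes\bE_n$ with the Hilbert--Schmidt operators $E_n\to L$. Then
$$(x\otimes\bs_n(\gamma))\zeta=x\,\zeta\,\sigma_n(\gamma)^*.$$
We use the Powers--St\o rmer inequality $\|a-b\|_2^2\le\|a^2-b^2\|_1$ for positive Hilbert--Schmidt operators \cite[6.2.4]{BO}. Here Schatten norms are taken with respect to the unnormalized trace.

We also fix a free ultrafilter $\cU$ on $\bN$. Limits in $n$ are taken along $\cU$, and ``almost all $n$'' means all $n$ in some member of $\cU$.

\section{Multiplicity spaces in a corona.}\label{sec:mult}

Let $B$ be an exact C*-algebra. Represent $B\otimes\cK$ faithfully and non-degenerately on a Hilbert space $L$. When $B=\bC$ we use the identity representation of $\cK$. Let $\cH$ be the Hilbert space ultraproduct of the spaces $L\otimes\bE_n$. A bounded sequence $y_n\in M(B\otimes\cK)\otimes\End(\bE_n)$ defines an operator $(y_n)$ on $\cH$, of norm $\lim\|y_n\|$. In particular $M(B\otimes\cK)$ acts by constant sequences, and $\Gamma$ acts by the sequences $(1\otimes\bs_n(\gamma))$. These two actions commute, and both are reduced by the subspace
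$$\cH_\infty=\{\zeta\in\cH\ :\ (B\otimes\cK)\zeta=0\}.$$
We obtain a representation
$$\Pi:\cQ(B)\otimes_{\max}C^*(\Gamma)\to B(\cH_\infty).$$

For a homomorphism $\lambda:C^*(\Gamma)\to\cQ(B)$, define projections
$$p^\lambda\in\cQ(B)\otimes_{\max}C^*(\Gamma),\qquad p^\lambda_n\in\cQ(B)\otimes\End(\bE_n)$$
as the images of $p$ under $\gamma\mapsto\lambda(\gamma)\otimes\gamma$ and $\gamma\mapsto\lambda(\gamma)\otimes\bs_n(\gamma)$, respectively. The following theorem is the tool behind all our results.

\begin{thm}\label{thm:tool}
Suppose we are given:
\begin{itemize}
\item An exact C*-algebra $B$ and a homomorphism $\lambda:C^*(\Gamma)\to\cQ(B)$.
\item An element $v\in\cQ(B)$ that commutes with the range of $\lambda$ and satisfies $v^*v=\lambda(1)$.
\end{itemize}
Assume that $u_n=(v\otimes1)p_n^\lambda+1-p^\lambda_n$ is unitary for almost all $n$. Then there are projections $c_n\in B\otimes\cK\otimes\End(\bE_n)$ such that:
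\begin{enumerate}
\item $\kappa[u_n]=[c_n]$ for almost all $n$.
\item The operator $(c_n)$ vanishes on $\cH_\infty^\perp$, and on $\cH_\infty$ it equals $\Pi\big(p^\lambda((\lambda(1)-vv^*)\otimes1)\big)$.
\end{enumerate}
\end{thm}

We prove this with the help of two lemmas. The first says that elements of the ideal cannot keep up with $\sigma_n$. Its proof is a case of Haagerup's Cauchy--Schwarz inequality \cite{Ha}.

\begin{lem}\label{lem:estimate}
If $x_s\in B\otimes\cK$ are contractions for $s\in S$, then
$$\lim_n\Big\|\frac1{|S|}\sum_{s\in S}x_s\otimes\bs_n(s)\Big\|\le\sqrt r.$$
\end{lem}

\begin{proof}
Put $X_n=|S|^{-1}\sum_sx_s\otimes\bs_n(s)$. Let $\zeta,\eta:E_n\to L$ be operators of rank at most $k$ with $\|\zeta\|_2=\|\eta\|_2=1$. Write their polar decompositions as $\zeta=a|\zeta|$ and $\eta=b|\eta|$. Then
$$\Tr\big(\eta^*x_s\zeta\sigma_n(s)^*\big)=\Tr\Big(\big(|\eta|^{1/2}b^*x_sa|\zeta|^{1/2}\big)\big(|\zeta|^{1/2}\sigma_n(s)^*|\eta|^{1/2}\big)\Big).$$
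By H\"older's inequality the first factor has Hilbert--Schmidt norm at most $1$. The square of the Hilbert--Schmidt norm of the second is $\Tr(|\eta|\sigma_n(s)|\zeta|\sigma_n(s)^*)$. Averaging over $s$ gives
$$|\langle X_n\zeta,\eta\rangle|^2\le\big\langle(\sigma_n\otimes\bs_n)(z)|\zeta|,|\eta|\big\rangle.$$
By Schur's lemma, the invariant vectors of $\sigma_n\otimes\bs_n$ are the scalar operators. On their orthogonal complement $z$ has norm at most $r$. Hence
\begin{equation}\label{eq:rank}
|\langle X_n\zeta,\eta\rangle|^2\le r+\frac{\Tr|\zeta|\,\Tr|\eta|}{d_n}\le r+\frac k{d_n}.
\end{equation}

Let $N$ be the C*-algebra ultraproduct of the algebras $\End(\bE_n)$. It acts faithfully on the ultraproduct $\bE$ of the spaces $\bE_n$. Let $\bs(s)\in N$ be the class of $(\bs_n(s))$, and put
$$X=\frac1{|S|}\sum_sx_s\otimes\bs(s)\in B\otimes\cK\otimes N.$$
Each vector in the algebraic tensor product of $L$ and $\bE$ is represented by a sequence of operators of bounded rank. Since $d_n\to\infty$, (\ref{eq:rank}) gives $\|X\|\le\sqrt r$.

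Finally, consider the natural homomorphism from $B\otimes\cK\otimes\prod_n\End(\bE_n)$ to the ultraproduct of the algebras $B\otimes\cK\otimes\End(\bE_n)$. It kills $B\otimes\cK\otimes I$, where $I$ is the ideal of sequences tending to $0$ along $\cU$. Since $B\otimes\cK$ is exact, it factors through $B\otimes\cK\otimes N$. Therefore $\lim\|X_n\|\le\|X\|$.
\end{proof}

\begin{lem}\label{lem:lift}
For almost all $n$ there is a projection $P_n\in M(B\otimes\cK)\otimes\End(\bE_n)$ lifting $p_n^\lambda$, such that $P=(P_n)$ vanishes on $\cH_\infty^\perp$ and equals $\Pi(p^\lambda)$ on $\cH_\infty$.
\end{lem}

\begin{proof}
Choose contractions $a_s\in M(B\otimes\cK)$ lifting $\lambda(s)$, with $a_{s^{-1}}=a_s^*$. Define self-adjoint contractions
$$Y_n=\frac1{|S|}\sum_{s\in S}a_s\otimes\bs_n(s),\qquad Y=(Y_n).$$
The subspace $\cH_\infty$ reduces $Y$. There, $Y$ is the image of $z$ under a possibly degenerate representation of $C^*(\Gamma)$. So its spectrum lies in $[-r,r]\cup\{1\}$, and its spectral projection at $1$ is $\Pi(p^\lambda)$.

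An approximate unit $(e_i)$ of $B\otimes\cK$ converges strongly on $\cH$ to the projection onto $\cH_\infty^\perp$. Lemma \ref{lem:estimate}, applied to $x_s=e_ia_se_i$, gives $\|e_iYe_i\|\le\sqrt r$. Thus $Y$ has norm at most $\sqrt r$ on $\cH_\infty^\perp$.

Choose $\sqrt r<\beta_0<\beta_1<1$. We have shown that $[\beta_0,\beta_1]$ misses the spectrum of $Y$. Then it misses the spectrum of $Y_n$ for almost all $n$, since otherwise approximate eigenvectors of the $Y_n$ would give an eigenvector of $Y$ with eigenvalue in this interval. Let $\chi$ be a continuous function equal to $0$ on $[-1,\beta_0]$ and to $1$ on $[\beta_1,1]$. Then $P_n=\chi(Y_n)$ is a projection for almost all $n$. The image of $Y_n$ in the quotient is $(\lambda\otimes\bs_n)(z)$, and $\chi(z)=p$, so $P_n$ lifts $p_n^\lambda$. Finally, $(P_n)=\chi(Y)$ is as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tool}]
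Let $t\in M(B\otimes\cK)$ lift $v$. It reduces $\cH_\infty$ and acts there as $\Pi(v\otimes1)$. The hypotheses on $v$ and Lemma \ref{lem:lift} show that, as operators on all of $\cH$,
$$tP=Pt,\qquad t^*tP=P.$$
Put $t_n=P_n(t\otimes1)P_n$. Then $\lim\|t_n^*t_n-P_n\|=0$. So for almost all $n$ the element $t_n^*t_n$ is invertible in the corner cut down by $P_n$, and
$$w_n=t_n(t_n^*t_n)^{-1/2}+1-P_n$$
is an isometry. The image of $t_n$ in the quotient is the partial isometry $(v\otimes1)p_n^\lambda$, so $w_n$ lifts $u_n$.

For almost all $n$ the element $u_n$ is unitary. Then $c_n=1-w_nw_n^*$ is a projection in $B\otimes\cK\otimes\End(\bE_n)$, and $\kappa[u_n]=[c_n]$. Put $c_n=0$ for the remaining $n$. On $\cH$ we have $(w_n)=tP+1-P$, so $(c_n)=P(1-tt^*)$. This gives (2).
\end{proof}

\subsection{A model on Hilbert space.}\label{sec:model}

We now produce data to which Theorem \ref{thm:tool} applies. Realize $\cQ$ as the Calkin algebra of
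$$H=\bigoplus_nE_n\otimes\ell^2(\bN),\qquad\text{and put}\qquad\pi(\gamma)=\bigoplus_n\sigma_n(\gamma)\otimes1.$$
Let $\delta_0,\delta_1,\dots$ be the standard basis of $\ell^2(\bN)$. For $J\subseteq\bN$, let $T_J$ act by the unilateral shift on the summands $E_n\otimes\ell^2(\bN)$ with $n\in J$, and by the identity on the others. This isometry commutes with $\pi(\Gamma)$, and
$$f_J=1-T_JT_J^*\quad\text{is the projection onto}\quad\bigoplus_{n\in J}E_n\otimes\delta_0.$$
We write $T$ and $f$ when $J=\bN$. We use the same symbols for operators and for their images in $\cQ$.

\begin{lem}\label{lem:model}
For $n\in J$, the element $(T_J\otimes1)p_n^\pi+1-p_n^\pi$ of $\cQ\otimes\End(\bE_n)$ is a unitary of class $\mathsf s$.
\end{lem}

\begin{proof}
The projection $p_n^\pi$ lifts to the projection onto the $\Gamma$-invariant vectors in $H\otimes\bE_n$. The $\sigma_k$ are irreducible and pairwise inequivalent, so the space of invariant vectors is $\bC\id_{E_n}\otimes\ell^2(\bN)$. On this space $T_J\otimes1$ is a single unilateral shift. Hence our element lifts to an isometry with one-dimensional cokernel.
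\end{proof}

Define the projection $e_J=p^\pi(f_J\otimes1)$ in $\cQ\otimes_{\max}C^*(\Gamma)$. For a homomorphism $\rho$ defined on $\cQ$, write $\tilde\rho=\rho\otimes\id$ for the induced homomorphism on $\cQ\otimes_{\max}C^*(\Gamma)$.

\begin{cor}\label{cor:model}
Let $B$ be exact and let $\rho:\cQ\to\cQ(B)$ be a homomorphism. Then $\kappa(\rho_*\mathsf s)\in K_0(B)^+$. If $B=\bC$, then $\Pi(\tilde\rho(e_J))$ has rank $\deg\rho$ for every $J\in\cU$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:tool} to $\lambda=\rho\circ\pi$ and $v=\rho(T_J)$, where $J\in\cU$. We have $p^\lambda=\tilde\rho(p^\pi)$ and $p_n^\lambda=(\rho\otimes\id)(p_n^\pi)$. By Lemma \ref{lem:model}, for $n\in J$ the element $u_n$ is a unitary of class $\rho_*\mathsf s$. Hence $\kappa(\rho_*\mathsf s)=[c_n]$ for almost all $n$, and this class is positive.

If $B=\bC$, this says that $c_n$ has rank $\deg\rho$ for almost all $n$. So $(c_n)$ has rank $\deg\rho$. Since $\lambda(1)-vv^*=\rho(f_J)$, part (2) of the theorem identifies $(c_n)$ with $\Pi(\tilde\rho(e_J))$.
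\end{proof}

\section{The index in coronas.}\label{sec:index}

\subsection{The Calkin algebra (Proof of Theorem \ref{thm:BDF}).}

Corollary \ref{cor:model} with $B=\bC$ gives $\deg\rho\ge0$. If $\theta$ is an automorphism then $\deg\theta=\pm1$, so $\deg\theta=1$ and $\theta$ preserves the index of every invertible element.

Let $x\in\cQ$ be normal. Then $\theta(x)$ is normal with the same spectrum, and $\theta(x)-\mu$ has the same index as $x-\mu$ for every $\mu$ outside the spectrum. These data classify normal elements of $\cQ$ up to unitary conjugacy \cite{BDF73}. So $\theta(x)$ is conjugate to $x$. \qed

\subsection{Stable coronas (Proofs of Theorem \ref{thm:positive} and Corollary \ref{cor:Sakai}).}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
Let $\rho:\cQ(A)\to\cQ(B)$ be a homomorphism and let $q\in A\otimes\cK$ be a projection. The map $x\mapsto q\otimes x$ sends $B(H)$ into $M(A\otimes\cK\otimes\cK(H))$, and sends compact operators into the ideal. Identifying $\cK\otimes\cK(H)$ with $\cK$, we obtain a homomorphism $j:\cQ\to\cQ(A)$.

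If $w$ is a unilateral shift on $H$, then $q\otimes w+(1-q)\otimes1$ is an isometry whose cokernel projection is $q$ tensored with a rank one projection. Thus $\kappa(j_*\mathsf s)=[q]$. By Corollary \ref{cor:model} applied to $\rho\circ j$,
$$\kappa\rho_*\kappa^{-1}[q]=\kappa((\rho\circ j)_*\mathsf s)\in K_0(B)^+.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Sakai}]
Suppose $M(A)/A\cong M(B)/B$. Both algebras are stable and nuclear, hence exact. Applying Theorem \ref{thm:positive} to the isomorphism and its inverse gives
$$(K_0(A),K_0(A)^+,K_1(A))\cong(K_0(B),K_0(B)^+,K_1(B)).$$
For stable AF algebras this is a complete invariant \cite{El76}.

It is also complete for stable classifiable algebras of real rank zero. Indeed, such an algebra is either purely infinite, with positive cone all of $K_0$, or stably finite, with a proper cone. In either case we can choose non-zero projections $q\in A$ and $q'\in B$ whose classes correspond. The corners $qAq$ and $q'Bq'$ are unital and classifiable. By real rank zero, their tracial states are exactly the states on their ordered $K_0$-groups. They therefore have the same $K$-theory and traces, and are isomorphic by the classification theorem \cite{CGSTW}. By Brown's stable isomorphism theorem, $A\cong qAq\otimes\cK\cong q'Bq'\otimes\cK\cong B$.

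The converse implication is clear.
\end{proof}

For example, two irrational rotation algebras have isomorphic stable coronas if and only if they are Morita equivalent.

\subsection{The Roe corona of the half-line (Proof of Theorem \ref{thm:Roe}).}

Recall that $C^*(\bN)$ is the closure of the locally compact, finite propagation operators on $\ell^2(\bN,H')$, where $H'$ is separable and infinite dimensional. Its $K$-theory vanishes by an Eilenberg swindle \cite[Section 6.4]{HR}. So the inclusion of $C^*(\bN)/\cK$ in the Calkin algebra of $\ell^2(\bN,H')$ is an isomorphism on $K_1$.

Embed $H$ isometrically in $\ell^2(\bN,H')$ by placing $E_n\otimes\delta_k$ at the point $n+k$. Each point receives a finite dimensional space. Extended by zero, the operators $\pi(\gamma)$ and $T$ have propagation at most $1$, so they belong to $C^*(\bN)$. Hence the unitaries of Lemma \ref{lem:model} lie in matrix algebras over the unitization of $C^*(\bN)/\cK$, and they represent the generator $\mathsf s$.

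Let $\theta$ be an automorphism of $C^*(\bN)/\cK$. Apply Theorem \ref{thm:tool} with $B=\bC$, $\lambda=\theta\circ\pi$ and $v=\theta(T)$. We get $\kappa(\theta_*\mathsf s)\ge0$. Since $\theta_*\mathsf s=\pm\mathsf s$, the sign is positive. \qed

\begin{rem}
The analogous statement for the uniform Roe corona $(\ell^\infty/c_0)\rtimes\bZ$ of the half-line is not a theorem of ZFC. Brian showed that under the Continuum Hypothesis the shift of $\ell^\infty/c_0$ is conjugate to its inverse \cite{Br}. A conjugating automorphism extends to the crossed product and reverses the index. So it matters that $C^*(\bN)$ has room for the large blocks $E_n$.
\end{rem}

\section{Anomalies of the Calkin algebra.}\label{sec:anomalies}

From now on $B=\bC$ and $L=H$. Put $\cA=\cQ\otimes_{\max}C^*(\Gamma)$ and $e=e_\bN$. We will find an irreducible representation of $\cA$ that is fixed by $\tilde\theta$ for every automorphism $\theta$ of $\cQ$. It plays the role that the defining representation plays for Roe algebras in \cite{Jo}.

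\subsection{An irreducible representation.}

Let $\iota_n:E_n\to H$ be the inclusion of $E_n\otimes\delta_0$. Define
$$\xi=(d_n^{-1/2}\iota_n)\in\cH,\qquad\tr_n(x)=d_n^{-1}\Tr(\iota_n^*x\iota_n),\qquad\varphi(x)=\lim_n\tr_n(x)=\langle x\xi,\xi\rangle$$
for $x\in B(H)$. Finite rank operators kill $\xi$ because $d_n\to\infty$. So $\xi$ is a unit vector in $\cH_\infty$, and $\varphi$ descends to a state on $\cQ$. The vector $\xi$ is fixed by $f$ and by all $\pi(\gamma)\otimes\gamma$. By Corollary \ref{cor:model} with $\rho=\id$, the projection $\Pi(e)$ has rank one, so its range is $\bC\xi$.

Let $\cH_0$ be the closure of $\Pi(\cA)\xi$, and let $\Pi_0$ be the restriction of $\Pi$ to $\cH_0$. An operator commuting with $\Pi_0(\cA)$ preserves the range of $\Pi_0(e)$, so it multiplies the cyclic vector $\xi$ by a scalar. Hence $\Pi_0$ is irreducible.

We need two lemmas. The first locates certain vectors in $\cH_0$, and the second identifies their states.

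\begin{lem}\label{lem:cyclic}
For every homomorphism $\lambda:C^*(\Gamma)\to\cQ$, the range of $\Pi(p^\lambda)$ is contained in $\cH_0$.
\end{lem}

\begin{proof}
Let $\zeta=(\zeta_n)$ be a unit vector in the range. It is fixed by all $\lambda(\gamma)\otimes\gamma$, so
\begin{equation}\label{eq:invariant}
\Pi(\lambda(1)\otimes1)\zeta=\zeta,\qquad\Pi(1\otimes\gamma)\zeta=\Pi(\lambda(\gamma)^*\otimes1)\zeta.
\end{equation}
If $a\in B(H)$ lifts $\lambda(\gamma)$, this says that $\|\zeta_n\sigma_n(\gamma)^*-a^*\zeta_n\|_2\to0$ and $\|aa^*\zeta_n-\zeta_n\|_2\to0$. It follows that
$$\|\sigma_n(\gamma)\zeta_n^*\zeta_n\sigma_n(\gamma)^*-\zeta_n^*\zeta_n\|_1\to0.$$
By the Powers--St\o rmer inequality, $|\zeta_n|$ is asymptotically invariant under $\sigma_n\otimes\bs_n$. By (\ref{eq:gap}) and Schur's lemma, $\big\||\zeta_n|-d_n^{-1/2}1\big\|_2\to0$. Extend the polar part of $\zeta_n$ to an isometry $v_n:E_n\to H$. Then $\zeta=(d_n^{-1/2}v_n)$.

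Let $q_n$ be the projection onto the span of the ranges of $v_1,\dots,v_{n-1}$. The contractions $(1-q_n)v_n$ have mutually orthogonal ranges, so
$$w=\sum_n(1-q_n)v_n\iota_n^*$$
converges strongly to a contraction on $H$. By (\ref{eq:growth}),
$$d_n^{-1}\|w\iota_n-v_n\|_2^2=d_n^{-1}\|q_nv_n\|_2^2\le(d_1+\dots+d_{n-1})/d_n\to0.$$
Thus $\zeta=\Pi(w\otimes1)\xi\in\cH_0$.
\end{proof}

\begin{lem}\label{lem:hypertrace}
Let $\psi$ be a state on $B(H)$ that is invariant under conjugation by $\pi(\Gamma)$. If $\psi(f_J)=1$ for every $J\in\cU$, then $\psi=\varphi$.
\end{lem}

\begin{proof}
Fix $J\in\cU$. Then $\psi(x)=\psi(f_Jxf_J)$, so we may regard $\psi$ as an invariant state on $B(f_JH)$. Normal states are weak* dense in the state space. By Day's convexity argument (see \cite[Section 6.2]{BO}), there is a net of density matrices $D_i$ on $f_JH$ such that $\Tr(D_i\,\cdot\,)\to\psi$ weak* and
$$\|\pi(s)D_i\pi(s)^*-D_i\|_1\to0\qquad(s\in S).$$
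By the Powers--St\o rmer inequality and (\ref{eq:gap}), the Hilbert--Schmidt distance from $D_i^{1/2}$ to its projection on the invariant vectors tends to $0$. The representation of $\Gamma$ on $f_JH$ is $\bigoplus_{n\in J}\sigma_n$. So by Schur's lemma this projection has the form $\sum_{n\in J}b_{i,n}\iota_n\iota_n^*$, with $b_{i,n}\ge0$.

Squaring, we see that $\psi$ is a weak* limit of convex combinations of the states $\tr_n$ with $n\in J$. Hence $\psi(x)\le\sup_{n\in J}\tr_n(x)$ for self-adjoint $x$. Taking the infimum over $J\in\cU$ gives $\psi(x)\le\varphi(x)$. Applying this to $-x$ as well gives equality.
\end{proof}

For an endomorphism $\rho$ of $\cQ$, define
$$F(\rho)=\{V\in B(\cH_0)\ :\ V\Pi_0(a)=\Pi_0(\tilde\rho(a))V\ \text{ for all }a\in\cA\}.$$
Since $\Pi_0$ is irreducible, $W^*V$ is a scalar for $V,W\in F(\rho)$. This scalar defines an inner product on $F(\rho)$.

\begin{prop}\label{prop:dimension}
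$\dim F(\rho)=\deg\rho$.
\end{prop}

\begin{proof}
Let $Z$ be the range of $\Pi(\tilde\rho(e))$. It has dimension $\deg\rho$ by Corollary \ref{cor:model}. With $\lambda=\rho\circ\pi$ we have $\tilde\rho(e)\le p^\lambda$, so $Z\subseteq\cH_0$ by Lemma \ref{lem:cyclic}. If $V\in F(\rho)$, then $V\xi=V\Pi_0(e)\xi\in Z$. The map $V\mapsto V\xi$ is injective because $\xi$ is cyclic. We show that it is onto $Z$.

Let $\zeta\in Z$ be a unit vector, and put $\psi(x)=\langle\Pi(\rho(x)\otimes1)\zeta,\zeta\rangle$ for $x\in B(H)$. By (\ref{eq:invariant}) this is a state. It is invariant under conjugation by $\pi(\Gamma)$, again by (\ref{eq:invariant}), because $1\otimes\gamma$ commutes with $\rho(x)\otimes1$.

For $J\in\cU$ we have $\Pi(\tilde\rho(e_J))\le\Pi(\tilde\rho(e))$. By Corollary \ref{cor:model} these projections have the same finite rank, so they are equal. Hence $\rho(f_J)\otimes1$ fixes $\zeta$, and $\psi(f_J)=1$. Lemma \ref{lem:hypertrace} now gives $\psi=\varphi$.

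For $x\in\cQ$ and $\gamma\in\Gamma$, apply (\ref{eq:invariant}) to $\zeta$ and to $\xi$ to get
$$\langle\Pi(\rho(x)\otimes\gamma)\zeta,\zeta\rangle=\psi(x\pi(\gamma)^*)=\varphi(x\pi(\gamma)^*)=\langle\Pi(x\otimes\gamma)\xi,\xi\rangle.$$
The elements $x\otimes\gamma$ span a dense subspace of $\cA$. So $\Pi_0(a)\xi\mapsto\Pi_0(\tilde\rho(a))\zeta$ extends to an isometry $V\in F(\rho)$, and $V\xi=\zeta$.
\end{proof}

\subsection{The fiber functor (Proof of Theorem \ref{thm:fiber}).}

For a morphism $t:\rho\to\rho'$ define
$$F(t):F(\rho)\to F(\rho'),\qquad F(t)V=\Pi_0(t\otimes1)V.$$
This is linear in $t$ and respects composition and adjoints. Every $V\in F(\rho)$ satisfies $V=\Pi_0(\rho(1)\otimes1)V$, so it also respects identity morphisms. By Proposition \ref{prop:dimension}, $F$ is a $*$-functor to $\Hilb$ with the required dimensions. We have $F(\id)=\bC1$.

If $V\in F(\rho)$ and $W\in F(\eta)$, then
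$$VW\Pi_0(a)=V\Pi_0(\tilde\eta(a))W=\Pi_0(\tilde\rho(\tilde\eta(a)))VW.$$
So multiplication of operators defines a map
$$\mu_{\rho,\eta}:F(\rho)\otimes F(\eta)\to F(\rho\circ\eta),\qquad V\otimes W\mapsto VW.$$
It is isometric, since $(V'W')^*VW=(V'^*V)(W'^*W)$. It is onto, since $\deg(\rho\circ\eta)=\deg\rho\cdot\deg\eta$. The maps $\mu_{\rho,\eta}$ are associative and unital because multiplication of operators is. They are natural because, for $t:\rho\to\rho'$ and $t':\eta\to\eta'$,
$$\Pi_0(t\rho(t')\otimes1)VW=\big(\Pi_0(t\otimes1)V\big)\big(\Pi_0(t'\otimes1)W\big).$$
Thus $(F,\mu)$ is a unitary tensor functor. \qed

\subsection{A no-go theorem (Proof of Theorem \ref{thm:anomalies}).}

Let $(\alpha,m)$ be an $\omega$-anomalous action of a group $G$ on $\cQ$. Then $(\tilde\alpha_g,m_{g,h}\otimes1)$ is an $\omega$-anomalous action on $\cA$. Each $\alpha_g$ has degree $1$, so by Proposition \ref{prop:dimension} there is an isometry intertwining $\Pi_0$ with $\Pi_0\circ\tilde\alpha_g$. Both representations are irreducible, so they are equivalent. By Proposition \ref{prop:breaking}, $[\omega]$ is trivial.

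If a unitary tensor category acts on $\cQ$, composing the action with $F$ gives a unitary fiber functor. Conversely, $\cQ$ is properly infinite and has trivial center. So the finite direct sums of the identity endomorphism form a full tensor subcategory of $\uEnd(\cQ)$ equivalent to $\Hilb$. Any unitary fiber functor therefore defines an action. \qed

\begin{rem}
The group $G$ above is arbitrary. Taking $G=\mathrm{Out}(\cQ)$ shows that the universal lifting obstruction in $H^3(\mathrm{Out}(\cQ),\text{U}(1))$ vanishes, just as it does for Roe algebras \cite{Jo}. On the other hand, the automorphisms constructed in \cite{PW} are inner on each separable subalgebra. We do not know whether ZFC proves that every automorphism of $\cQ$ has this property.
\end{rem}

\end{document}
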